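\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\Q}{\mathcal Q}
\newcommand{\G}{\mathcal G}
\newcommand{\Reg}{\mathcal R}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\p}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\mathbf S}
\newcommand{\be}{\mathbf e}
\newcommand{\bA}{\boldsymbol A}
\newcommand{\bB}{\boldsymbol B}
\newcommand{\bC}{\boldsymbol C}
\newcommand{\bM}{\boldsymbol M}
\newcommand{\SO}{\mathrm{SO}(3)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
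\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Order in the triangular antiferromagnet]{Three-Sublattice Order in the Triangular\\ Heisenberg Antiferromagnet with Large Spin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82B10, 82B28; Secondary 82B20, 82D40}
\keywords{Frustrated quantum magnets; continuous symmetry breaking; renormalisation group; complex weights}

\begin{abstract}
We consider the quantum Heisenberg antiferromagnet with nearest neighbour interaction on the triangular lattice. For every sufficiently large spin $S$, integer or half-integer, we prove that all translation invariant ground states have long-range order of the $120^\circ$ type, with sublattice magnetisation $S(1-o(1))$. The model has a sign problem, and the proof does not use reflection positivity. We rewrite the model exactly as a three-dimensional system of $\SO$-valued spins with a complex action, and we control this system on all scales by a block spin renormalisation group. The multiscale analysis is carried out in full.
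\end{abstract}

\maketitle

\section{Introduction}

Our aim is twofold. The first is to prove that the ground states of the basic frustrated quantum magnet are magnetically ordered when the spin is large. The second is to give a renormalisation group proof of non-abelian symmetry breaking for a class of lattice models with complex weights.

The magnet in question has the Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{\langle x,y\rangle}\bS_x\cdot\bS_y ,
\end{equation}
where the sum runs over the edges of the triangular lattice and the $\bS_x$ are spin-$S$ operators. Classical spins minimise \eqref{eq:H} by pointing in three coplanar directions at angles of $120^\circ$, one on each sublattice. Whether this order survives quantum fluctuations has been discussed since Anderson \cite{And} proposed a spin liquid ground state for $S=\frac12$. Spin wave theory \cite{JL} and numerical work \cite{BLLP,CTS} indicate that it does survive, and the expected long distance theory is the $\SO$ sigma model of Dombre and Read \cite{DR}. To our knowledge the order has not been proved for any value of $S$.

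The known theorems on Heisenberg antiferromagnets rest on reflection positivity and the infrared bound of \cite{FSS}. Dyson, Lieb and Simon \cite{DLS} proved N\'eel order on $\mathbb Z^d$, $d\ge3$, and the method was extended to ground states in \cite{NP,KLS}. Recently a bootstrap proof for the square lattice was given in \cite{CWNSK}, and \cite{Hub} treats the half-filled Hubbard model and nearly uniform couplings by comparison with reflection positive systems. The ferromagnet, which is not reflection positive, was shown to order in $d\ge3$ in \cite{Ope}. Large spin has been exploited through coherent states by Lieb \cite{Lie} and by Biskup, Chayes and Starr \cite{BCS}; the latter work needs chessboard estimates and a temperature that is not too low in terms of $S$. None of these results applies to \eqref{eq:H}. The mirror lines of the triangular lattice pass through sites, and the lattice is not bipartite, so that neither reflection positivity nor Marshall's sign rule is available.

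We show that, for all large $S$, \emph{every} translation invariant ground state has correlations close to the classical ones, uniformly in the distance. In particular none of them is a spin liquid. The threshold on $S$ is not explicit, and small spins, including $S=\frac12$, remain open.

Concerning the second aim, low temperature order for classical $N$-vector models was obtained with the renormalisation group by Balaban, in a series of papers from \cite{Bal95} to \cite{Bal98}. For the complex action of the Bose gas the small field flow is analysed in \cite{BFKT}. We use block spins as in \cite{GK,Bal95}, polymer activities with large field regulators as in \cite{BY}, and fluctuation covariances of finite range as in \cite{BGM}. Regulators that exhaust almost the whole Gaussian action were introduced in \cite{ABKM}, and discrete null Lagrangians are used to repair a local energy in \cite{CDKM,ABKM}. We need versions of both devices and prove them here.

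The results are stated in Section~\ref{s:main}, and Section~\ref{s:preview} outlines the proof.

\section{Setting and Main Results}\label{s:main}

We first state the results for the antiferromagnet, then an abstract result on complex weights, and finally show that the second implies the first.

\subsection{General setup}
Let $e_1,e_2,e_3\in\R^2$ be unit vectors with sum zero and let $\T$ be the lattice they generate. Let $\sigma:\T\to\mathbb Z/3\mathbb Z$ be the homomorphism with $\sigma(e_i)=1$ and let $\T_0$ be its kernel. Denote by $\mathsf r$ and $\mathsf p$ the rotations of spin space $\R^3$ by $2\pi/3$ and $\pi$ about $\hat z=(0,0,1)$. The classical pattern is
\[
n_x=\mathsf r^{\sigma(x)}(1,0,0).
\]
A $\T_0$-invariant state of the infinite system is a \emph{ground state} if it minimises the energy per site. By \cite{BKR} this agrees with the usual definition by local stability.

\subsection{Main results for the antiferromagnet}

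\begin{theorem}\label{t:lro}
There are $S_0$ and $c>0$ such that for every $S\in\frac12\mathbb N$ with $S\ge S_0$, every translation invariant ground state $\omega$ of \eqref{eq:H} satisfies
\[
\bigl|\omega(\bS_x\cdot\bS_y)-S^2\,n_x\cdot n_y\bigr|\le S^{2-c}\qquad\text{for all }x,y\in\T .
\]
\end{theorem}

\begin{theorem}\label{t:ssb}
The constants can be chosen so that, for $S\ge S_0$ and every extremal $\T_0$-invariant ground state $\omega$, there is $R\in\SO$ with $|\omega(\bS_x)-S\,Rn_x|\le S^{1-c}$ for all $x\in\T$.
\end{theorem}

Extremal ground states exist by the Krein--Milman theorem. Thus both the spin rotations and the lattice translations are spontaneously broken.

\subsection{Main result for abstract complex weights}
Let $\LL=\T\times\mathbb Z$, let $e_0$ be the unit vector in the time direction, and put $\sigma(e_0)=0$. We work on tori $\LL_N=\LL/N\LL$ with $N\in3\cdot4^{\mathbb N}$. The edges are the pairs $(x,x+e_\mu)$, $0\le\mu\le3$. The faces are the horizontal triangles and the vertical rectangles. An \emph{edge field} $F$ takes values in $\R^3$ and changes sign when an edge is reversed. We write $F_\mu(x)$ for its value on $(x,x+e_\mu)$, $dF(f)$ for its sum around a face $f$, and $\nabla u$ for the gradient of a function on sites. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm, and a subscript restricts it to a set.

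Identify the Lie algebra of $\SO$ with $\R^3$, so that $|\log R|\le\pi$ is the rotation angle. For a parameter $\beta>0$ and a configuration $\p:\LL_N\to\SO$ we put
\[
F_{(x,x')}=F_{(x,x')}(\p)=\sqrt\beta\,\log(\p_x^{-1}\p_{x'}).
\]
Functions of $F$ are invariant under the global rotations $\p\mapsto R\p$. We write $d\p$ for the product Haar measure and ignore null sets.

Let $\G_m$ be the group generated by the following maps of configurations:
\begin{itemize}
\item the twisted translations $\p_x\mapsto\p_{x-a}\,\mathsf r^{-\sigma(a)}$, $a\in m\LL$;
\item the rotation of $\LL$ by $2\pi/3$ about the time axis;
\item the time reversal $\p_{(x,t)}\mapsto\p_{(x,-t)}\,\mathsf p$;
\item the time reflection $\p_{(x,t)}\mapsto\p_{(x,-t)}$.
\end{itemize}
We also use auxiliary angles $\vartheta_e$ on the edges, which are carried along by these maps. A function, or a family of functions together with their supports, is \emph{$\G_m$-symmetric} if the generators preserve it. Here the time reflection is always combined with complex conjugation and with $\vartheta\mapsto-\vartheta$.

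\begin{definition}\label{d:adm}
Let $c_0,C_0>0$. A weight is \emph{admissible} if it has the form
\[
\Psi(\p)=\prod_f\varsigma_f\int\exp\Bigl(-c_0\|F\|^2-\sum_\alpha W_\alpha(\p,\vartheta)\Bigr)\,d\vartheta ,
\]
with $d\vartheta$ the uniform probability measure, and the following conditions hold.
\begin{enumerate}
\item[(A1)] The sign $\varsigma_f=\pm1$ is a function of $F$ on the face $f$, and equals $1$ if $|F|\le c_0\sqrt\beta$ there. The family $(\varsigma_f)$ is $\G_2$-symmetric.
\item[(A2)] $W_\alpha$ is a function of $F$ and $\vartheta$ on a connected set $D_\alpha$ of edges, and the family is $\G_1$-symmetric. Moreover $\re W_\alpha\ge0$ and $|W_\alpha|\le\beta c_\alpha$, where $\sum_{\alpha:\,e\in D_\alpha}c_\alpha e^{|D_\alpha|}\le C_0$ for every edge $e$.
\item[(A3)] If $|F|\le c_0\sqrt\beta$ within distance $5$ of a set $T$ of sites, then $W_\alpha(\p\,e^{u/\sqrt\beta},\vartheta)$, with $u=0$ off $T$, extends holomorphically to $|u_x|\le c_0\sqrt\beta$, $x\in T$, with modulus at most $\beta c_\alpha$.
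\item[(A4)] Near $\p\equiv1$ the function $W_\alpha$ is independent of $\vartheta$, and it vanishes at $\p\equiv1$ together with its first derivatives.
\end{enumerate}
\end{definition}

The imaginary part of the action is not assumed to be small.

\begin{theorem}\label{t:abs}
Given $c_0,C_0$ there are $\beta_0$ and $c>0$ with the following property. If $\beta\ge\beta_0$, $N\ge\beta$ and $\Psi$ is admissible, then $\int\Psi\,d\p\neq0$, and for all $x_1,x_2\in\LL_N$ and all unit vectors $o_1,o_2\in\R^3$
\[
\Bigl|\frac{\int(\p_{x_1}o_1)\cdot(\p_{x_2}o_2)\,\Psi\,d\p}{\int\Psi\,d\p}-o_1\cdot o_2\Bigr|\le\beta^{-c}.
\]
\end{theorem}

In order to reach all ground states we perturb $H$ slightly. For $v\in\T_0\setminus\{0\}$ let $v_1,v_2,v_3$ be the images of $v$ under the rotations by multiples of $2\pi/3$, and put
\[
H_s=H+s\sum_x\sum_{j=1}^3\bS_x\cdot\bS_{x+v_j}.
\]
Let $\langle\cdot\rangle_{N,s}$ be the Gibbs state of $H_s$ on $\T/N\T$ at inverse temperature $4\tau N/S$.

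\begin{proposition}\label{p:emb}
There are absolute constants $\tau,c_0,C_0>0$, and for every $v$ there is $s_0>0$, such that the following holds for $S\ge1/\tau$, $0\le s\le s_0$ and large $N$. There is an admissible weight $\Psi$ with $\beta=S$ such that, for $x\ne y$,
\[
\langle\bS_x\cdot\bS_y\rangle_{N,s}=(S+1)^2\,\frac{\int(\p_{(x,0)}n_x)\cdot(\p_{(y,0)}n_y)\,\Psi\,d\p}{\int\Psi\,d\p}.
\]
\end{proposition}

\subsection{Informal preview of the proof}\label{s:preview}
Three difficulties have to be overcome.

The first is to find an exact classical representation with a local action. We keep the time step fixed instead of taking a Trotter limit. Viewed as a system of $2S$ spins $\frac12$ per site, the model is then at high temperature uniformly in $S$, and the logarithm of the coherent state kernel has a convergent local expansion.

The second is the Berry phase. It is linear in $F$ with a coefficient of order $\sqrt S$, and linear terms are relevant under renormalisation. The symmetries of the lattice force every linear term to be a null Lagrangian, on every scale (Lemma~\ref{l:null}).

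The third is that the Gaussian approximation is complex, so that each integrated variable costs a large factor in absolute value. This matters only in the first renormalisation step. There analyticity lets us attach a small factor to each variable that is really integrated. After that step the quadratic action is almost real, because its homogenised limit is real by symmetry.

Proposition~\ref{p:emb} is proved in Section~\ref{s:emb}, and Theorem~\ref{t:abs} in Sections~\ref{s:descr}--\ref{s:final}.

\subsection{The abstract theorem implies the results for the antiferromagnet}

\begin{proof}[Proof of Theorem~\ref{t:lro}]
Fix $v$ and $s\in(0,s_0]$, and let $\omega_s$ be a limit point of $\langle\cdot\rangle_{N,s}$ as $N\to\infty$. Write $\mathsf e(\cdot)$ for the energy per site of $H$ and $\mathsf u(\omega)=\sum_j\omega(\bS_0\cdot\bS_{v_j})$. The temperature tends to zero, so $\omega_s$ minimises $\mathsf e+s\mathsf u$. Since $\omega$ minimises $\mathsf e$, it follows that $\mathsf u(\omega)\ge\mathsf u(\omega_s)$. Proposition~\ref{p:emb} and Theorem~\ref{t:abs} give $\mathsf u(\omega_s)\ge3S^2-3S^{2-c}$. As $\bS_0\cdot\bS_{v_j}\le S^2$, we obtain
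\begin{equation}\label{eq:same}
S^2-3S^{2-c}\le\omega(\bS_0\cdot\bS_v)\le S^2\qquad(v\in\T_0\setminus\{0\}).
\end{equation}

For a set $A$ of sites put $\bS_A=\sum_{x\in A}\bS_x$. Up to a constant, $H=\frac14\sum_\triangle|\bS_\triangle|^2$, summed over all elementary triangles. The coherent state with directions $n_x$ has $\langle|\bS_\triangle|^2\rangle=3S$. Hence $\omega(|\bS_\triangle|^2)\le6S$ for both kinds of triangles. This implies $\omega(\bS_x\cdot\bS_{y'})=-S^2/2+O(S^{3/2})$ for neighbours $x,y'$. If $y-y'\in\T_0$, then $\omega(|\bS_y-\bS_{y'}|^2)\le 6S^{2-c}+2S$ by \eqref{eq:same}. The Cauchy--Schwarz inequality gives the remaining cases, with a smaller $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ssb}]
The ground states form a face of the set of $\T_0$-invariant states, so $\omega$ is ergodic. Therefore the mean of $\omega(\bS_x\cdot\bS_{x+v})$ over $v\in\T_0$ is $|\omega(\bS_x)|^2$. Apply \eqref{eq:same} to the average of the three translates of $\omega$. This shows that each of the three sublattice magnetisations has length $S-O(S^{1-c})$. By the energy bound above their sum has length at most $\sqrt{3S}$. The claim follows, again with a smaller $c$.
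\end{proof}

\section{Reformulation of the Antiferromagnet as a Model with Complex Weights}\label{s:emb}

In this section we prove Proposition~\ref{p:emb}, after two lemmas. The constants $C$ and $c$ are absolute.

\subsection{A discrete null Lagrangian}
The rotations $e^{F_e/\sqrt\beta}$ around a face multiply to $1$. Hence
\begin{equation}\label{eq:curl}
|dF(f)|\le C\beta^{-1/2}\|F\|_f^2\qquad\text{for }F=F(\p).
\end{equation}

\begin{lemma}\label{l:null}
Every $\G_1$-symmetric complex linear form $\ell(F)=\sum_{x,\mu}\ell_\mu(x)\cdot F_\mu(x)$ on edge fields can be written as $\sum_f\ell_f\cdot dF(f)$ with a $\G_1$-symmetric family of terms. Each $\ell_f$ is a real linear combination, with bounded coefficients, of at most two of the $\ell_\mu(x)$.
\end{lemma}

\begin{proof}
The coefficients do not depend on time. Time reversal gives $\mathsf p\ell_i=\ell_i$ for $i\ge1$ and $\mathsf p\ell_0=-\ell_0$. Thus $\ell_i(x)$ is parallel to $\hat z$. By the translations and the rotation it is independent of $x$ and $i$. The horizontal part of $\ell$ is therefore $\sum\ell_1\cdot dF(f)$, summed over the triangles $f=(x,x+e_1,x+e_1+e_2)$.

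Next, $\ell_0(x)=\mathsf r^{\sigma(x)}\ell_0(0)$ is orthogonal to $\hat z$, so $\nabla^\top\nabla\ell_0=9\ell_0$. The vertical part of $\ell$ equals $\frac19\sum_{x,i\ge1}\nabla_i\ell_0\cdot\nabla_iF_0$. We may replace $\nabla_iF_0$ by $\nabla_iF_0-\nabla_0F_i=dF$, since the added terms sum to zero over time.
\end{proof}

\subsection{A cluster expansion for one time step}
Realise $\bS_x$ as the sum of $2S$ spin-$\frac12$ operators $\mathbf s$, on the symmetric subspace of $2S$ qubits. Let $A$ run over the triangles and the pairs $\{x,x+v_j\}$, and put
\[
\mathsf T=\exp\Bigl(-\frac1S\sum_A\tau_A|\bS_A|^2\Bigr).
\]
We take $\tau_A=\tau$ for triangles and $\tau_A=2s\tau$ for pairs. Then $\mathsf T$ is proportional to $e^{-4\tau H_s/S}$.

\begin{lemma}\label{l:cluster}
Let $\max|\tau_A|\le c$. Let $\varrho_x$ be complex $2\times2$ matrices with trace $1$ and trace norm less than $7$, and put $\mu_A=\sum_{x\in A}2\tr(\mathbf s\varrho_x)$. Then
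\[
\operatorname{Tr}\Bigl(\mathsf T\bigotimes_x\varrho_x^{\otimes2S}\Bigr)=\exp\Bigl(-S\sum_A\tau_A\,\mu_A\cdot\mu_A-\sum_{\mathcal X}f_{\mathcal X}\Bigr).
\]
Here $\mathcal X$ runs over connected families of sets $A$, and $f_{\mathcal X}$ is a holomorphic function of the $\varrho_x$ on their sites. It satisfies $|f_{\mathcal X}|\le S\prod_{A\in\mathcal X}C|\tau_A|$ and $|f_{\{A\}}|\le C(S|\tau_A|^2+|\tau_A|)$.
\end{lemma}

\begin{proof}
We use the usual high temperature expansion, see \cite{Par}, for complex $\tau_A$ with $|\tau_A|\le\tau_0$. The exponent of $\mathsf T$ is a sum of terms of norm at most $\tau_0/S$, each acting on at most two qubits. Every qubit occurs in at most $CS$ terms.

Expand the exponential and group the terms that occur into sets connected through qubits. The trace becomes the partition function of a polymer gas. A polymer with $n$ terms has activity at most $49^n(e^{\tau_0/S}-1)^n$, and at most $(CS)^n$ of them contain a given qubit. For small $\tau_0$, independent of $S$, the activities therefore satisfy $\sum_{\gamma\ni i}|z(\gamma)|e^{|\gamma|}\le1$ for each qubit $i$, where $|\gamma|$ counts qubits. Under this condition the theorem of Koteck\'y and Preiss \cite{KP} gives a holomorphic logarithm whose modulus is at most the number of qubits involved.

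The terms of first order in the $\tau_A$ are $-\tau_A(S\mu_A\cdot\mu_A+O(1))$. Remove $-S\tau_A\mu_A\cdot\mu_A$, and let $-f_{\mathcal X}$ collect the remaining Taylor terms that contain exactly the $\tau_A$ with $A\in\mathcal X$. It vanishes unless $\mathcal X$ is connected. Setting all other $\tau_A$ to zero and using Cauchy's estimate gives the bounds.
\end{proof}

\subsection{Proof of Proposition~\ref{p:emb}}\

\emph{Step 1. Coherent states.}
Lift $\p$ to $\mathrm{SU}(2)$ in any way and put $\Omega_x=\p_xn_x$. The projections onto the vectors $(\p_x|n_x\rangle)^{\otimes2S}$ integrate to a multiple of the identity. When weighted with $(S+1)\Omega_x$ they integrate to the same multiple of $\bS_x$, see \cite{Lie}. Inserting them in $\operatorname{Tr}\mathsf T^N$ gives the asserted formula with the weight
\begin{equation}\label{eq:weight}
\prod_t\operatorname{Tr}\Bigl(\mathsf T\bigotimes_x\bigl(\p_{(x,t)}|n_x\rangle\langle n_x|\p_{(x,t+1)}^{-1}\bigr)^{\otimes2S}\Bigr),
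\end{equation}
which depends only on $\Omega$.

For an edge $e=(x,x')$ let $u_e=\exp(-iF_e\cdot\mathbf s/\sqrt S)$, so that $\p_x^{-1}\p_{x'}=\epsilon_eu_e$ with $\epsilon_e=\pm1$. On a time edge the matrix in \eqref{eq:weight} is $\epsilon_ea_e$, where $a_e=\p_x|n_x\rangle\langle n_x|u_e^{-1}\p_x^{-1}$ does not depend on the lift.

Consider the rectangles above the edges $(x,x+e_i)$ with $x\in2\T$. Every time edge lies in one or three of them, and every horizontal edge in none or two. So the product of $\epsilon_e^{2S}$ over all time edges equals $\prod_f\varsigma_f$, where $\varsigma_f=\prod_{e\in f}\epsilon_e^{2S}$ for these rectangles and $\varsigma_f=1$ otherwise. The sign $\prod_{e\in f}\epsilon_e$ is the ordered product of the $u_e$ around $f$. Hence (A1) holds.

If $|\tr a_e|\le\frac14$ we replace $a_e$ by $a_e+\frac14e^{i\vartheta_e}\mathbf 1$. Averaging over $\vartheta_e$ restores $a_e^{\otimes2S}$, and the new trace has modulus in $[\frac14,\frac34]$. In all cases $\varrho=a_e/\tr a_e$ now has trace norm at most $6$, so Lemma~\ref{l:cluster} applies to every time step.

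\emph{Step 2. The main terms.}
The vectors $\p_x\hat z$ and $\Omega_x\times\sum_{i=1}^3\Omega_{x+e_i}$ are orthogonal to $\Omega_x$. Let $\psi_x\in[-\pi,\pi]$ be the angle between them. Given $\Omega$, these angles are independent and uniform. We may therefore multiply the weight by $\prod_xe^{-S\psi_x^2}$. The action is then the sum of
\begin{itemize}
\item the \emph{main terms} $k_e=-2S\log\tr a_e+i\sqrt S\,n_x\cdot F_e$ on time edges, $\tau S\mu_\triangle\cdot\mu_\triangle$, and $S\psi_x^2$;
\item the \emph{Berry term} $-i\sqrt S\sum_xn_x\cdot F_0(x)$;
\item the \emph{small terms} $f_{\mathcal X}$, and $S\tau_A\mu_A\cdot\mu_A$ for pairs $A$.
\end{itemize}
These families are invariant under global rotations and are $\G_1$-symmetric. Indeed, time reflection sends $a_e$ to its adjoint. Time reversal sends $a_e$ to its adjugate, and this anti-automorphism maps $\mathbf s$ to $-\mathbf s$ and fixes $\mathsf T$.

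The main terms vanish to second order at $\p\equiv1$. Since $|\tr a_e|^2=1-\frac14|\nabla_0\Omega|^2$ before the replacement, we have
\[
\re k_e\ge\tfrac S8|\nabla_0\Omega_x|^2,\qquad
\re\mu_\triangle\cdot\mu_\triangle\ge\tfrac12\Bigl|\sum_{x\in\triangle}\Omega_x\Bigr|^2-C\sum_{x\in\triangle}|\nabla_0\Omega_x|^2 .
\]
Suppose that $|\nabla_0\Omega|$, $|\sum_\triangle\Omega|$ and $|\psi|$ are at most $r$ within distance $3$ of an edge $e$. On each triangle $\Omega$ is then within $Cr$ of a pattern $Rn$. Adjacent triangles share two non-parallel spins, so one $R$ serves for all of them. The bound on $\psi$ puts $\p$ within $Cr$ of $R$ at both ends of $e$. Hence $|F_e|^2\le CSr^2$.

Add to each triangle term $\frac1{12}$ of the $k_e$ at its vertices, taken from those terms. For small $\tau$ all real parts are then nonnegative. Next share each main term equally among the sites within distance $5$ of it. The main terms are thereby regrouped into one term for each site $x$, with real part at least $c\tau\sum_{e\ni x}|F_e|^2$.

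\emph{Step 3. The other terms.}
For a small term $\alpha$ let $D_\alpha$ consist of the edges between its sites at the two times, and of all edges within distance $|v|$ of any pair involved. By Lemma~\ref{l:cluster} the term is bounded by $Sc'_\alpha$, where
\[
\sum_{\alpha:\,e\in D_\alpha}c_\alpha'\,e^{2|D_\alpha|}\le C\tau^2
\]
if $\tau$ is small, $S\ge1/\tau$, and $s\le s_0(v)$.

Its differential at $\p\equiv1$ is a linear form on gradients. Extend it to all edge fields on $D_\alpha$ by orthogonal projection and call it $\sqrt S\,\ell_\alpha(F)$. By Cauchy's estimate $\|\ell_\alpha\|\le C|D_\alpha|^Cc'_\alpha$. Subtract from the term its value at $\p\equiv1$ and $\sqrt S\ell_\alpha(F)$. The remainder is at most $C|D_\alpha|^Cc_\alpha'\|F\|_{D_\alpha}^2$. This is Taylor's formula if $\|F\|_{D_\alpha}\le c\sqrt S/|D_\alpha|$, and it is trivial otherwise.

Apply Lemma~\ref{l:null} to the sum of the Berry term and all $\sqrt S\ell_\alpha$. The Berry term is imaginary. By \eqref{eq:curl} we obtain face terms that vanish to second order and have real part at least $-C\tau^2\|F\|_f^2$.

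Now add to each remainder and each face term the multiple of $\|F\|^2$ on its support that makes its real part nonnegative. In total this adds at most $C\tau^2|F_e|^2$ for each edge. For a fixed small $\tau$ we can subtract this amount, and a further $c_0|F_e|^2$, from the main terms and keep their real parts nonnegative. The resulting terms $W_\alpha$ satisfy (A2) and (A4).

They also satisfy (A3) if $c_0$ is small. The functions $f_{\mathcal X}$ and $\mu_A$ are holomorphic in each $\varrho_x$, and those $\varrho_x$, $F_e$, $k_e$, $\psi_x^2$ that involve a site of $T$ are analytic near constant configurations. \qed

\section{Description of the Multiscale Analysis}\label{s:descr}

Here we define a class of densities and state that the block spin transformation preserves it.

\subsection{Choice of parameters}
Fix a smooth function $w\ge0$ on $\R^3$ with compact support and $\sum_{y\in\LL}w(\cdot-y)=1$. We take it invariant under the rotation and the time reflection of $\LL$. From now on $C$ and $c$ depend only on $w,c_0,C_0$, also when they appear as exponents.

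We choose a large power $\Gamma$ of $4$, and then large integers $A_1\ll A_2\ll A_3\ll A_4$, in this order. A \emph{scale} is a triple $(m,\kappa,\beta)$ in which $m$ is a power of $4$, large in terms of all these constants, and
\[
1\le\kappa\le m^{1/100},\qquad m^{A_4}\le\beta\le\exp(m^{1/100}).
\]
With it we associate
\[
\rho=m^{1/4},\qquad \eps=m^{-A_2},\qquad\delta=\eps^{3/4},\qquad E=m^{10A_1}.
\]
The blocking factor is $L=m^{A_3}$ in the first step. In all later steps it is $L=m^{A_1}$, so that $E=L^{10}$. The next scale is
\[
(m',\kappa',\beta')=(\Gamma m,\ \Gamma^{1/100}\kappa,\ L\beta),
\]
and a prime always refers to it.

\subsection{Polymers and regulators}
The points of $m\LL$ in $\LL_N$ are called \emph{blocks}, and sets of blocks are called \emph{polymers}. Two polymers are \emph{separated} if their distance exceeds $100m$. A polymer is \emph{connected} if it cannot be split into separated parts. The $10m$-neighbourhood of $X$ is denoted by $X^+$.

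A quadratic form $\Q$ on edge fields is \emph{standard} if it is real, $\G_1$-symmetric, invariant also under untwisted translations, has range at most $\rho$, and satisfies
\[
2\kappa^{-1}\|F\|^2\le\Q(F)\le\kappa\|F\|^2 .
\]
For a polymer $U$ put $\theta_U(e)=\cos\phi(\dist(e,U)/m)$. Here $\phi$ is $0$ on $[0,20]$, is $\pi/2$ on $[30,\infty]$, and is linear in between. The \emph{regulator} is
\[
\Reg_U(F)=\Q(\theta_UF)-\kappa^{-1}\|\theta_UF\|^2 .
\]
It is additive over separated polymers. Adding the same expression with $\sin\phi$ in place of $\cos\phi$ gives $\Q(F)-\kappa^{-1}\|F\|^2$, up to an error $C\kappa\rho^5m^{-2}\|F\|^2$. Hence
\begin{equation}\label{eq:ims}
\kappa^{-1}\|\theta_UF\|^2\le\Reg_U(F)\le\Q(F)-\tfrac3{4\kappa}\|F\|^2 .
\end{equation}

The observable is encoded by formal vectors $\lambda_1,\lambda_2$. Let $\mathbb A$ be the commutative complex algebra generated by their components, with the relations $\lambda_i^a\lambda_i^b=0$ for $i=1,2$. We equip it with the $\ell^1$ norm of the coefficients. Given two marked sites $x_1,x_2$ and $O\in\mathbb A$ without constant term, we write $O[\p]=O(\p_{x_1}^{-1}\lambda_1,\p_{x_2}^{-1}\lambda_2)$. We always require $|O|\le10$, and that $O$ has no terms $\lambda_1^a\lambda_2^b$ unless $\dist(x_1,x_2)\le20m$.

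\begin{definition}
Let $N\ge m^2$. A density is \emph{regular} at the scale $(m,\kappa,\beta)$, with observable $O$, if it is a nonzero complex multiple of
\[
e^{-\Q(F)+O[\p]}\sum_XK(X,\p),
\]
where $\Q$ is standard and the $\mathbb A$-valued activity $K$ has the following properties.
\begin{enumerate}
\item[(K0)] $K(\emptyset)=1$, and $K$ is multiplicative over separated polymers. $K(X)$ depends only on $\p$ in $X^+$, and on $\lambda_i$ only if $x_i\in X^+$. It is invariant under simultaneous rotations of $\p$ and $\lambda$. At $\lambda=0$ the family is $\G_m$-symmetric.
\item[(K1)] $|K(X)|\le\delta^{|X|}\sum_{U\subset X}e^{\Reg_U(F)-E|U|}$ for all $X$.
\item[(K2)] $|K(b)|\le\eps(1+\|F\|_{b^+})^3+e^{\Reg_b(F)-E}$ for single blocks $b$.
\end{enumerate}
\end{definition}

\subsection{The block spin transformation}
The \emph{barycentre} of points $R_i\in\SO$ with weights $w_i$ is the minimiser of $\sum w_i\dist(\cdot,R_i)^2$. It is unique almost everywhere. Indeed, the minimum is a Lipschitz function of the $R_i$, and its gradient determines the minimiser wherever it exists. The barycentre commutes with left and right multiplication. For nearby points it is analytic and agrees to first order with the weighted mean.

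The sites $y$ of $\LL_{N/L}$ are called \emph{cells}. We place $y$ at the point $Ly$, and \emph{coarse distance} means distance divided by $L$. Put $w_y(x)=w(x/L-y)$, so that $\sum_yw_y=1$ and $\sum_xw_y(x)=L^3$. Let $\Phi_y$ be the barycentre of $\p$ with weights $w_y(\cdot)$. For $V:\LL_{N/L}\to\SO$ define
\[
\xi_y=\sqrt{\beta'}\log(V_y^{-1}\Phi_y),\qquad\Psi'(V)=\mathrm{const}\int\Psi(\p)\,e^{-\|\xi\|^2}d\p .
\]
The integral of $e^{-\|\xi\|^2}$ over $V$ does not depend on $\p$. We can therefore fix the constant so that $\int\Psi'dV=\int\Psi\,d\p$. The new marked sites are cells nearest to $x_1$ and $x_2$.

\begin{proposition}\label{p:step}
Let $N\ge Lm'^2$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\Psi$ is regular with observable $O$, $|O|\le9$, and $L=m^{A_1}$.
\item[(b)] $\Psi$ is an admissible weight times $e^{O[\p]}$, $|O|\le9$, $L=m^{A_3}$, and $\kappa=\kappa(c_0,C_0)$ is a suitable constant.
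\end{enumerate}
Then $\Psi'$ is regular at the next scale, with an observable $O'$ such that $|O'-O|\le1/m$.
\end{proposition}

Case (a) is proved in Sections~\ref{s:quad}--\ref{s:lin} and case (b) in Section~\ref{s:first}.

\section{Estimates for the Quadratic Forms}\label{s:quad}

In this section we introduce the fluctuation field and study its Gaussian approximation.

\subsection{Fluctuation variables}
Let $R_x$ be the barycentre of $V$ with weights $w_\cdot(x)$, and write
\[
\p_x=R_x\,e^{\zeta_x/\sqrt\beta}.
\]
Then $d\p_x=\mathrm{const}\cdot e^{-j(\zeta_x)}d\zeta_x$. Here $j\ge0$, $j(\zeta)=O(|\zeta|^2/\beta)$ near $0$, and $j=\infty$ for $|\zeta|>\pi\sqrt\beta$.

Let $F'$ be the edge field of $V$, formed with $\beta'$. For any edge field let $F'(y\to y')$ be its sum along a shortest lattice path, averaged over such paths. Put $\bar\zeta_y=L^{-3}\sum_xw_y(x)\zeta_x$ and
\begin{align*}
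(IF')_{(x,x')}&=L^{-1/2}\sum_{y,y'}w_y(x)w_{y'}(x')F'(y\to y'),\\
(JF')_y&=L^{-3}\sum_{x,y'}w_y(x)w_{y'}(x)F'(y\to y').
\end{align*}
The first sum vanishes for $x=x'$. Hence the $k$-th differences of the kernel of $I$ are $O(L^{-3/2-k})$, and its three horizontal components sum to $O(L^{-5/2})$. We compare the two vectors
\[
\be=(F,\ \xi,\ 0),\qquad\be^\ell=(\nabla\zeta+IF',\ \sqrt L\,\bar\zeta+JF',\ dF').
\]
The second is defined for every coarse edge field $F'$, and we call its first entry $F^\ell$. Taylor's formula and \eqref{eq:curl} give
\begin{equation}\label{eq:lin}
|\be-\be^\ell|\le L^C\beta^{-1/2}\quad\text{wherever }|F'|,|\zeta|\le L^9\text{ within coarse distance }C.
\end{equation}

\begin{lemma}\label{l:coer}
For every cell $y$,
\[
\sum_{e\ni y}|F'_e|^2+L^{-2}\sum_xw_y(x)|\zeta_x|^2\le C\|\be^\ell\|^2,
\]
where the norm is taken within coarse distance $C$ of $y$. The same holds with $\be$ in place of $\be^\ell$ if $|\zeta|\le\pi\sqrt\beta$ there.
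\end{lemma}

\begin{proof}
All sums and norms are over neighbourhoods of $y$ of bounded coarse radius. The Poincar\'e inequality, proved by summing along paths, gives
\[
L^{-6}\sum_{x,x'}\beta'\dist(\p_x,\p_{x'})^2\le C\|F\|^2.
\]
By the minimality of $\Phi_{y'}$ and the triangle inequality, $L^{-3}\sum_x\beta'\dist(\p_x,V_{y'})^2\le C\|\be\|^2$ for all $y'$ near $y$. This bounds $F'$, hence $\beta'\dist(R_x,V_y)^2$, and hence $\zeta$.

For $\be^\ell$, write locally $F'=\nabla v+O(\|dF'\|)$ and put $u=\zeta+L^{-1/2}\sum_{y'}w_{y'}v_{y'}$. Up to $O(\|dF'\|)$, the first two entries of $\be^\ell$ are $\nabla u$ and $\sqrt L\,\bar u-v$. The same argument now applies in $\R^3$.
\end{proof}

\subsection{A Gaussian measure of finite range}
Let $\Q$ be a complex quadratic form of range at most $\rho$ and norm at most $\kappa$, with $\re\Q(F)\ge\kappa^{-1}\|F\|^2$. The brackets $\langle\cdot,\cdot\rangle$ below are bilinear. Put
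\[
\mathcal E(F,\xi,\xi')=\Q(F)+\|\xi\|^2+\|\xi'\|^2,\qquad\mathcal J(F',\zeta)=\mathcal E(\be^\ell),\qquad\langle\zeta,\bA\zeta\rangle=\mathcal J(0,\zeta).
\]
Consider $\bA^{-1}$, the linear map that sends $F'$ to the stationary point of $\mathcal J(F',\cdot)$, and the stationary value. Let $\bC$, $\bM$ and $\Q^\flat$ be these three objects, with their kernels cut off at coarse distance $\rho$. Define
\[
\eta=\zeta-(\re\bM)F',\qquad h=(\im\bM)F',\qquad\mathcal V(\eta,h)=\langle\eta-ih,\bC^{-1}(\eta-ih)\rangle .
\]
Let $\gamma$ be the complex Gaussian measure of total mass $1$ proportional to $e^{-\mathcal V(\eta,h)}d\eta$. For real $\Q$ it is a centred probability measure.

\begin{lemma}\label{l:gauss}
We have $\|\nabla\bM F'\|+L^{-1}\|\bM F'\|\le C\kappa^2\|F'\|$ and
\begin{equation}\label{eq:split}
\mathcal J(F',\zeta)=\Q^\flat(F')+\mathcal V(\eta,h)+\mathcal T(F',\eta).
\end{equation}
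Here $\mathcal T$ is a quadratic form whose coefficients at coarse distance $r$ are at most $\exp(-m^{1/5}(1+r/\rho))$. For real $\Q$ the form $\Q^\flat$ lies between $(C\kappa)^{-1}\|F'\|^2$ and $C\kappa\|F'\|^2$.

Integrals with respect to $\gamma$ factorise over sets at coarse distance greater than $\rho$. For a set $T$ of sites and any $\tilde h$ that equals $h$ on $T$, the marginal density on $T$ satisfies
\begin{equation}\label{eq:marg}
|\gamma_T(\eta)|\le L^{C|T|}\sup_{\eta\text{ off }T}e^{-\re\mathcal V(\eta,\tilde h)}.
\end{equation}
\end{lemma}

\begin{proof}
Use the norm $\|F'\|+\|\nabla\zeta\|+L^{-1}\|\zeta\|$. In this norm $\mathcal J$ is bounded by $C\kappa$, and by Lemma~\ref{l:coer} its real part is coercive with constant $c/\kappa$. This gives the bounds on $\bM$ and $\Q^\flat$ before the cut-off.

Conjugating $\bA$ with $\exp(a\dist(\cdot,x)/L)$ changes its form by at most $C\kappa a$. With $a=c\kappa^{-2}$, the Combes--Thomas argument bounds the kernels of the three objects by $L^Ce^{-ar}$. Expand $\bC^{-1}=\bA\sum_{n\ge0}((\bA^{-1}-\bC)\bA)^n$ in the norm on kernels with weight $e^{ar/2}$. The kernel of $\bC^{-1}-\bA$ is then at most $L^Ce^{-a\rho/4-ar/2}$. Since $a\rho\ge cm^{0.23}$, we obtain \eqref{eq:split}.

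The factorisation holds because $\gamma$ has covariance $\bC/2$. The exponent of $\gamma_T$ is the stationary value of $\mathcal V(\cdot,\tilde h)$ in the variables off $T$. Its Hessian is a Schur complement of norm at most $L^C$, which bounds the normalisation. Finally, let $P$ be a quadratic polynomial whose quadratic part $P_2$ has positive real part, and let $\eta_1+i\eta_2$ be its stationary point. Then $P(\eta_1)=P(\eta_1+i\eta_2)-P_2(\eta_2)$. So the real part of the stationary value is at least the infimum of $\re P$ over real arguments. This proves \eqref{eq:marg}.
\end{proof}

\subsection{Smoothness of the background}
Put $\bB=\nabla\bM+I$. For real $\Q$ we then have $F^\ell=\bB F'+\nabla\eta$.

\begin{lemma}\label{l:smooth}
Let $\Q$ be standard and $G=\bB F'$. At every site,
\begin{equation}\label{eq:smooth}
|G|\le m^CL^{-3/2}\|F'\|,\qquad|\nabla G|+|G_1+G_2+G_3|\le m^CL^{-5/2}\|F'\|,
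\end{equation}
where the norm is taken within coarse distance $2\rho$.

Let $\bar\bA=\nabla^\top\Q\nabla+L^{-2}$. The entries of $\bC-\bar\bA^{-1}$ are at most $C\kappa^2L^{-1/2}$. The restrictions of $\bC$ and $\bar\bA^{-1}$ to any $b^+$ have spectrum in $[m^{-C},m^C]$.
\end{lemma}

\begin{proof}
The cut-offs cause negligible errors, so we ignore them. The minimiser $\zeta$ solves
\[
\nabla^\top\Q\nabla\zeta=-\nabla^\top\Q IF'-L^{-5/2}\sum_yw_y\,(\sqrt L\,\bar\zeta+JF')_y .
\]
The $k$-th differences of the right hand side have norm at most $m^CL^{-1-k}\|F'\|$. The operator on the left commutes with translations, and its symbol at momentum $p$ is at least $c|p|^2/\kappa$. Hence $\|\nabla^{k+1}\zeta\|\le m^CL^{-k}\|F'\|$ for $0\le k\le3$. The Sobolev inequality on cubes of side $L$ gives \eqref{eq:smooth}, because $\nabla_1+\nabla_2+\nabla_3$ is a combination of second differences. The norm can be localised since $\bB$ has finite range.

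Both $\bA$ and $\bar\bA$ lie between $c\kappa^{-1}(\nabla^\top\nabla+L^{-2})$ and $C\kappa$. In three dimensions the diagonal entries of their inverses are therefore at most $C\kappa$, which gives the spectral bounds. It also shows that the columns of $\bA^{-1}$ have norm at most $C\kappa L$. By Fourier transform those of $\bar\bA^{-1}$ have norm at most $C\kappa L^{1/2}$. Now use the resolvent identity and $\|\bA-\bar\bA\|\le CL^{-2}$.
\end{proof}

\section{The Renormalisation Map and the Large Field Estimate}\label{s:map}

We now construct $K'$ and prove (K0) and (K1) in case (a). We keep $h$ and real parts in the formulas, so that they can be used again in case (b).

\subsection{Definition of the new activity}
A quadratic form $\sum_eF_e\cdot(\Q F)_e$, or a sum over sites or faces, is divided among the cells by inserting the weights $w_y$, evaluated at midpoints. Let $\Delta_y$ be the share of $y$ in
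\[
\mathcal E(\be)-\mathcal E(\be^\ell)+\sum_xj(\zeta_x).
\]
We add the terms of $O[V]-O[\p]$ to the $\Delta_y$ of the corresponding marked cells.

Write $\|F'\|_y$ for the norm within distance $3\rho$ of $y$. In Section~\ref{s:lin} we choose a standard form $\Q'$, an observable $O'$, and functions $P_y$ of $V$ within distance $3\rho$ of $y$. They satisfy
\begin{equation}\label{eq:P}
\begin{gathered}
\sum_yP_y=\mathrm{const}+(\Q^\flat-\Q')(F')+(O'-O)[V],\\
\|\Q^\flat-\Q'\|\le1/m,\qquad|P_y|\le\hat\eps\,(1+\|F'\|_y^2),
\end{gathered}
\end{equation}
with $\hat\eps=\eps L^C$. The $P_y$ are invariant under simultaneous rotations, are $\G_1$-symmetric at $\lambda=0$, and depend on $\lambda_i$ only within distance $C$ of the $i$-th marked cell. By \eqref{eq:split},
\begin{equation}\label{eq:rep}
\Psi'=\mathrm{const}\cdot e^{-\Q'(F')+O'[V]}\int e^{-\sum\Delta_y-\sum P_y-\mathcal T}\sum_XK(X)\,d\gamma .
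\end{equation}
The integrand vanishes unless all $|\eta_x|\le\beta$. In $\mathcal T$ we may therefore replace $\eta_x$ by $0$ when $|\eta_x|>\beta$. Then $e^{-\mathcal T}=\prod(1+t)$, with one factor for each pair of sites or coarse edges. We call the functions $t$ \emph{tails}. They satisfy $|t|\le\beta^3\exp(-m^{1/5}(1+r/\rho))$.

A cell $y$ is \emph{large} if $|F'_e|>L^6$ for some $e\ni y$, or if $|\eta_x|>L^7$ for some $x$ with $w_y(x)>0$. Let $Y$ be the set of large cells. At coarse distance greater than $3\rho$ from $Y$, the estimate \eqref{eq:lin} applies and $|\Delta_y|\le L^C\beta^{-1/2}$.

We expand the integrand in five kinds of \emph{objects}:
\begin{enumerate}
\item[(1)] a \emph{seed}, which is a cell with a label $0$ or $1$;
\item[(2)] a cell with the factor $e^{-\Delta_y}-1$;
\item[(3)] a cell with the factor $e^{-P_y}-1$;
\item[(4)] a tail, with the factor $t$;
\item[(5)] a connected polymer, with the factor $K(X)$.
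\end{enumerate}
Each object has a connected \emph{footprint}. This is the cell itself, the union of the shortest segments joining the pair, or the $100m$-neighbourhood of $X$.

For a set of objects let $Y_0$ and $Y_1$ be the seeds with the respective labels. Let $\hat Y_0$ consist of the cells within $5\rho$ of $Y_0$. Let $Z$ consist of the cells within coarse distance $10\rho$ of the footprint of some object other than a seed with label $1$. The set of objects is a \emph{diagram} if its polymers are separated, no object of kind (2) lies in $\hat Y_0$, and $Y_1\cap Z=\emptyset$. Its value is
\begin{equation}\label{eq:val}
(-1)^{|Y_1|}\,1_{\{Y\cap Z=Y_0\}}\,1_{\{Y_1\subset Y\}}\,\exp\Bigl(-\sum_{y\in\hat Y_0}\Delta_y\Bigr)\prod(\text{factors}).
\end{equation}
Summation over $Y_1$ turns the indicators into $1_{\{Y=Y_0\}}$. Hence the values of all diagrams add up to the integrand of \eqref{eq:rep}.

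Next we assign new blocks to the objects, independently and at random, which keeps the symmetries intact.
\begin{itemize}
\item A cell goes to a nearest new block, with ties broken uniformly.
\item A polymer $\{b\}$ chooses a cell $y$ with probability $w_y(b)$ and is then treated like $y$.
\item Any other polymer of diameter at most $L$ goes to one new block within coarse distance $m'$ of its footprint, chosen uniformly.
\item Every remaining object receives all new blocks within coarse distance $m'$ of its footprint.
\end{itemize}
Define $K'(X')$ as the sum over diagrams of the $\gamma$-integral of \eqref{eq:val}, multiplied by the probability that the union of the assigned blocks is $X'$.

The integral in \eqref{eq:rep} equals $\sum_{X'}K'(X')$. Each term of $K'(X')$ involves only variables within coarse distance $2m'$ of $X'$. If $X'$ splits into separated parts, the diagram splits accordingly. There are no constraints between the two parts, and the integral factorises by Lemma~\ref{l:gauss}. The whole construction respects the symmetries, since $\sigma(La)=\sigma(a)$. Thus (K0) holds for $K'$.

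\subsection{The large field estimate}
Fix a diagram, an assignment with union $X'$, and a subset $U$ of the union of its polymers. Let $U'$ consist of the blocks $B\in X'$ that received a seed or have $|F'_e|^2>mE'$ somewhere in $B^+$. Put $F'_*=\theta_{U'}F'$. A star denotes linear quantities computed from $(F'_*,\eta)$.

Let $\chi$ be the indicator of the event that all seeds are large and that $Y_0$ contains every large cell within coarse distance $10\rho$ of $Y_0\cup U$. With $\lambda=0$ define
\[
\Xi=\chi\,\exp\Bigl(-\re\sum_{y\in\hat Y_0}\Delta_y+\Reg_U(F)\Bigr),\qquad
\N=\|F'_*\|^2+L^{-2}\|\eta\|^2+\|\nabla\eta\|_{\rm out}^2 .
\]
The last norm is taken over the edges at coarse distance greater than $5\rho$ from $Y_0$. The function $\Xi$ depends on $\eta$ only in the set $\D$ of sites within coarse distance $11\rho$ of $Y_0\cup Y_1\cup U$.

\begin{lemma}\label{l:large}
For all $\eta$,
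\[
\Xi\,e^{-\re\mathcal V(\eta,h_*)}\le\exp\Bigl(\Reg'_{U'}(F')-E'|U'|-\frac{3\N}m-L^{10}|Y_0\cup Y_1|+\frac E4|U|\Bigr).
\]
\end{lemma}

\begin{proof}
Assume that $\Xi\ne0$. Let $\be^\circ$ equal $\be$ within coarse distance $4\rho$ of $Y_0$, and $\be_*^\ell$ elsewhere. Denote its first entry by $F^\circ$. Near $Y_0$ the starred and unstarred quantities agree. At distances between $3\rho$ and $6\rho$ from $Y_0$ the estimate \eqref{eq:lin} applies. Since $j\ge0$, it follows that
\begin{equation}\label{eq:hyb}
\re\Bigl(\mathcal J(F'_*,\zeta_*)+\sum_{y\in\hat Y_0}\Delta_y\Bigr)\ge\mathcal E(\be^\circ)-|Y_0| .
\end{equation}
Near each cell, $\be^\circ$ agrees with $\be$, or with $\be^\ell_*$ up to the error \eqref{eq:lin}. So Lemma~\ref{l:coer} and the bound on $\bM$ give
\begin{equation}\label{eq:hybc}
\|F_*'\|^2\le C(\|\be^\circ\|^2+|Y_0|),\qquad\N\le C\kappa^4(\|\be^\circ\|^2+|Y_0|).
\end{equation}

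On the support of $\theta_U$ we have $F-F^\circ=\bB(F'-F'_*)$, up to the error \eqref{eq:lin}. Only edges with $|F'|\le L^6$ contribute here. By \eqref{eq:smooth} the difference is at most $m^CL^{9/2}$. Together with \eqref{eq:ims} this yields
\begin{equation}\label{eq:raise}
\mathcal E(\be^\circ)-\Reg_U(F)\ge\tfrac1{2\kappa}\|\be^\circ\|^2-m^CL^9|U| .
\end{equation}
By \eqref{eq:split}, \eqref{eq:hyb} and \eqref{eq:raise}, the logarithm of the left hand side of the claim is at most
\[
\re\Q^\flat(F'_*)+|\mathcal T(F'_*,\eta)|-\tfrac1{2\kappa}\|\be^\circ\|^2+|Y_0|+\tfrac E4|U| .
\]
If $\Gamma$ is large, \eqref{eq:hybc} shows that
\[
\tfrac1{2\kappa}\|\be^\circ\|^2\ge\tfrac2{\kappa'}\|F'_*\|^2+m^{-1/10}\N-|Y_0|.
\]
By \eqref{eq:P}, $\re\Q^\flat(F'_*)-\frac2{\kappa'}\|F'_*\|^2\le\Reg'_{U'}(F')$. Moreover $|\mathcal T|\le\N/m$. Finally, the definitions of large cells and of $U'$ give $\N\ge c(L^{12}|Y_0\cup Y_1|+mE'|U'|)$. The claim follows.
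\end{proof}

\subsection{Proof of (K1)}\label{s:K1}
Bound each single block by (K2) and each other polymer by (K1). This produces a sum over $U$ of $e^{\Reg_U-E|U|}$ times small factors.

The factor $(1+\|F\|_{b^+})^3$ is at most $L^C$ unless $b$ is within coarse distance $5\rho$ of $Y_0$. The exceptional blocks cost at most $\beta^{CL^4}\le e^{L^5}$ per seed. The $\lambda$-dependence of $\Delta_y$ in $\hat Y_0$ costs a constant.

A factor of kind (3) is at most $m^CE'\hat\eps$ if its block is not in $U'$. Otherwise it is at most $m^C\hat\eps\exp(m^{-3}\|F'\|_y^2)$, and the product of these exponentials is at most $e^{\N/m}$.

It remains to integrate $\Xi$. We use \eqref{eq:marg} with $T=\D$, and Lemma~\ref{l:large}. A second factor $e^{-\N/m}$ makes the integral converge, at the total cost
\[
L^{C|\D|}\le\exp\bigl(L^4(|Y_0\cup Y_1|+|U|)\bigr).
\]
After summing over $U$, the integral of \eqref{eq:val} is bounded by $e^{\Reg'_{U'}-E'|U'|}$ times a product of weights, one for each object:
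\[
\begin{array}{c|c|c|c|c|c}
\text{seed}&\text{kind (2)}&\text{kind (3)}&\text{tail}&\text{single block}&\text{other polymer}\\\hline
e^{-L^8}&\beta^{-1/3}&m^CE'\hat\eps&\sup|t|&\eps L^C&(2\delta)^{|X|}
\end{array}
\]
A polymer with $|X|\ge2$ receives at most $|X|/2$ new blocks. This is clear if its diameter is at most $L$. Otherwise $|X|\ge L/(100m)$, and it receives at most $C(1+|X|m/L)$ blocks. Recall also that $\delta^2\le\eps$, and that at most $C^n$ connected polymers of size $n$ contain a given block.

Hence, with $\nu=\eps L^C$, every new block $B$ satisfies
\begin{equation}\label{eq:sum}
\sum_{o}\ \sum_{\pi\ni B}\mathrm{weight}(o)\,\mathbb P(o\text{ receives }\pi)\,\nu^{-|\pi|}\le1 ,
\end{equation}
where $o$ runs over the objects. The sum over diagrams and assignments with union $X'$ is therefore at most $\nu^{|X'|}e^{|X'|}$, and
\begin{equation}\label{eq:K1}
|K'(X')|\le(e\nu)^{|X'|}\sum_{U'\subset X'}e^{\Reg'_{U'}(F')-E'|U'|}.
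\end{equation}
Since $e\nu\le\delta'$ for $A_2\gg A_1$, this proves (K1).

\section{Linearisation of the Renormalisation Map}\label{s:lin}

In this section we choose $P_y$ and prove (K2). This completes case (a).

\subsection{Extraction}
For $u:b^+\to\R^3$ let $K_b(u)=K(b,e^{u/\sqrt\beta})$ if $\max|u_x|\le L^4$, and let $K_b(u)=0$ otherwise. Extend such a $u$ by zero. Then $\Reg_b\le m^CL^8$, so (K2) gives $|K_b(u)|\le\eps m^C(1+\|u\|)^3$. Put
\[
k_b(z)=\int K_b(z+\eta)\,d\gamma,\qquad z_b(x)=(\bB F')(b\to x).
\]
We differentiate the Gaussian density and use the spectral bounds of Lemma~\ref{l:smooth}. The first three derivatives of $k_b$ are then at most $\eps m^C$ for $\|z\|\le1$. Combined with the cubic growth of $k_b$, this gives for all $z$
\begin{equation}\label{eq:taylor}
\bigl|k_b(z)-k_b(0)-Dk_b(0)z-\tfrac12D^2k_b(0)(z,z)\bigr|\le\eps m^C\|z\|^3 .
\end{equation}
We treat the linear and quadratic terms at $\lambda=0$, and then the terms containing $\lambda$.

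\emph{Linear terms.} Since $m$ divides $L$, the linear form $F'\mapsto\sum_bDk_b(0)z_b$ is $\G_1$-symmetric on the coarse lattice. By Lemma~\ref{l:null} it equals $\sum_f\ell_f\cdot dF'(f)$, with $|\ell_f|\le\eps L^C$. Let $\mathsf n_y$ be the share of $y$ in this sum.

\emph{Quadratic terms.} Define $\bar k_b$ like $k_b$, with $\bar\bA^{-1}$ in place of $\bC$. By Lemma~\ref{l:smooth} the two Hessians at $0$ differ by at most $\eps m^CL^{-1/2}$. For a linear map $g:\R^3\to\R^3$ let $q_b(g)$ be the value of the form $\frac12D^2\bar k_b(0)$ at $z(x)=g(x-b)$.

The form $q_b$ has the symmetries of $\G_m$ that fix $b$. The rotation by $2\pi/3$ has no fixed vector in the plane, so it excludes terms that couple $g(e_0)$ to the horizontal part of $g$. The time reflection then shows that $q_b$ is \emph{real}. It depends on $b$ only through $\sigma(b)$. Let $m^3\bar q$ be the average of its three values.

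For an edge field $G$ define $g_x$ by $g_x(e_0)=G_0(x)$ and $g_x(e_i)=G_i(x)-\frac13(G_1+G_2+G_3)(x)$. Put $\bar q(G)=\sum_x\bar q(g_x)$ and
\[
\Q'(F')=\Q^\flat(F')-\bar q(\bB F').
\]
By \eqref{eq:smooth}, $\|\Q'-\Q^\flat\|\le\eps m^C$. Hence $\Q'$ is standard at the next scale if $\Gamma$ is large. Let $\bar q_y$ be the share of $y$ in $\bar q(\bB F')$.

By \eqref{eq:smooth}, $z_b(x)$ differs from $g_b(x-b)$ by at most $m^CL^{-5/2}\|F'\|_y$ when $w_y(b)>0$. Both $g_x$ and $w_y$ vary only on the scale $L$, while $q_b$ has period $3m$. Therefore
\begin{equation}\label{eq:quad}
\Bigl|\sum_bw_y(b)\tfrac12D^2k_b(0)(z_b,z_b)-\bar q_y\Bigr|\le\eps m^CL^{-1/2}\|F'\|_y^2 .
\end{equation}

\emph{Terms containing $\lambda$.} Write $k_b(0)=k_b^0+O_b$, where $k_b^0\in\mathbb C$ and $O_b$ has no constant term. Only boundedly many $O_b$ are nonzero. Mixed terms occur in them only if both marks lie in $b^+$. Put $O'=O+\sum_bO_b$, so that $|O'-O|\le\eps m^C\le1/m$.

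Finally define
\[
P_y=\sum_bw_y(b)\bigl(k_b^0+O_b[V]+Dk_b(0)z_b\big|_{\lambda=0}\bigr)-\mathsf n_y+\bar q_y .
\]
The linear terms cancel in $\sum_yP_y$, and \eqref{eq:P} holds.

\subsection{Proof of (K2)}
Let $B$ be a new block. If $\Reg'_B(F')\ge E'$, then (K2) follows from (K1). Otherwise \eqref{eq:ims} gives $\|F'\|_{B^+}^2\le\kappa'E'$, which we now assume.

By the bounds of Section~\ref{s:K1}, all diagrams together contribute $O(\eps^{5/4})$ to $K'(B)$, with two exceptions. These are the diagrams that consist of one single block, and those that consist of one cell of kind (3). The latter have integral $-P_y+O(\eps^2L^C)$, because large cells have probability at most $e^{-L}$.

Consider a single block $b$, and let $\bar\p$ be the configuration with $\eta=0$. Write $\bar\p_b^{-1}\p_x=e^{u_x/\sqrt\beta}$ for $x\in b^+$. For $|\eta_x|\le L^7$ the map $\eta_x\mapsto u_x$ differs from $\eta_x\mapsto z_b(x)+\eta_x$ by at most $L^C\beta^{-1/2}$ in $C^1$. Moreover $|z_b|\le m^CL^{7/2}$.

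The event $\max|u_x|>L^4$ therefore has probability at most $e^{-L}$. Its contribution is negligible by (K2) and by Lemma~\ref{l:large} with $U=\{b\}$. On its complement we change variables from $\eta$ to $u$. This changes the Gaussian density by a factor $1+O(L^C\beta^{-1/2})$. So the integral of the diagram is $k_b(z_b)+O(\eps^2)$, evaluated at $\bar\p_b^{-1}\lambda$. Near a mark, $\bar\p_b$ is within $L^C\beta^{-1/2}$ of the marked value of $V$.

Thus $K'(B)$ is, up to $O(\eps^{5/4})$, a sum of at most $m^C$ expressions
\[
\sum_bw_y(b)k_b(z_b)-P_y
\]
with coefficients in $[0,1]$. We estimate such an expression term by term.
\begin{itemize}
\item The constants cancel.
\item The linear terms leave $\mathsf n_y$, which is negligible by \eqref{eq:curl}.
\item The quadratic terms are controlled by \eqref{eq:quad}.
\item The remainders \eqref{eq:taylor} sum to at most $\eps m^CL^3(L^{-3/2}\|F'\|_y)^3$.
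\item The boundedly many terms with $\lambda$ leave at most $\eps m^C(\|z_b\|+\|z_b\|^3)$.
\end{itemize}
Altogether
\[
|K'(B)|\le\eps\,m^CL^{-1/2}(1+\|F'\|_{B^+})^3+C\eps^{5/4}.
\]
Since $\eps'=\Gamma^{-A_2}\eps$, this gives (K2) when $A_1$ is large. Proposition~\ref{p:step}(a) is proved. \qed

\section{The First Step}\label{s:first}

We turn to Proposition~\ref{p:step}(b). There are no polymers now, but the quadratic form is complex.

\subsection{Set-up}
By (A4), the Taylor expansion of $W_\alpha(e^{u/\sqrt\beta})$ starts with a quadratic form in $\nabla u$. Extend it to all edge fields on $D_\alpha$ by orthogonal projection onto gradients and call it $q_\alpha$. Then $\re q_\alpha\ge0$, and $\|q_\alpha\|\le C|D_\alpha|^Cc_\alpha$ by (A3). Hence
\[
\Q(F)=c_0\|F\|^2+\sum_{|D_\alpha|\le\rho}q_\alpha(F)
\]
is $\G_1$-symmetric, and Lemma~\ref{l:gauss} applies to it with a constant $\kappa$.

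We use the construction of Section~\ref{s:map} with the following changes.
\begin{itemize}
\item In $\Delta_y$ the difference $\Q(F)-\Q(F^\ell)$ is replaced by
\[
c_0(\|F\|^2-\|F^\ell\|^2)+\sum_{|D_\alpha|\le\rho}\bigl(W_\alpha-q_\alpha(F^\ell)\bigr).
\]
The term $\alpha$ is weighted with the mean of $w_y$ over $D_\alpha$.
\item The functions $e^{-W_\alpha}-1$ with $|D_\alpha|>\rho$ are additional tails, with footprint $D_\alpha$ and bound $2\beta c_\alpha$.
\item The signs $\varsigma_f$ within coarse distance $4\rho$ of $Y_0$ are included in \eqref{eq:val}. All other signs equal $1$ when $Y=Y_0$.
\item The independent angles $\vartheta$ are integrated together with $\eta$. All estimates are uniform in them.
\end{itemize}
Away from large cells we still have $|\Delta_y|\le L^C\beta^{-1/2}$, by (A3) and (A4).

On the left of \eqref{eq:hyb}, each $\alpha$ now contributes a convex combination of $\re W_\alpha$ and $\re q_\alpha$, which is nonnegative. So \eqref{eq:hyb} holds with $\kappa^{-1}\|\be^\circ\|^2$ in place of $\mathcal E(\be^\circ)$. As $U=\emptyset$, Lemma~\ref{l:large} remains valid once we have found $\Q'$.

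\subsection{The block action is almost real}

\begin{lemma}\label{l:hom}
There is a standard form $\Q'$ at the next scale with $\|\Q^\flat-\Q'\|\le m^C/L$. The entries of $\im\bM$ are at most $m^C/L$.
\end{lemma}

\begin{proof}
We use the two-scale expansion of periodic homogenisation. The form $\Q$ has period $3$. For a constant edge field $g=(g_0,\dots,g_3)$, let $\psi[g]$ be the periodic function of mean zero for which $\Sigma[g]=\Q(g+\nabla\psi[g])$ is divergence free. Let $\bar\Q g$ be the mean of $\Sigma[g]$. Pairing $\Sigma[g]$ with the complex conjugate of $g+\nabla\psi[g]$ shows that $\re\bar\Q(g)\ge c_0|g|^2$, and clearly $\|\bar\Q\|\le C$.

By the time reflection, $\re\bar\Q$ is even in $g_0$ and $\im\bar\Q$ is odd. By the rotation,
\begin{equation}\label{eq:im}
\im\bar\Q(g)=g_0\cdot\mathsf B\,(g_1+g_2+g_3)
\end{equation}
for some matrix $\mathsf B$. The form $\tilde\Q(F)=\sum_x\re\bar\Q(F(x))$ is standard if the constant $\kappa$ is large enough. Let $\Q'$ and $\tilde\bM$ be the objects $\Q^\flat$ and $\bM$ that belong to $\tilde\Q$.

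Let $\|F'\|=1$ and $G=\nabla\tilde\bM F'+IF'$. By Lemma~\ref{l:smooth}, $\|\nabla G\|$ and $\|G_1+G_2+G_3\|$ are at most $m^C/L$. Consider the trial function
\[
\zeta_x=(\tilde\bM F')_x+\psi[G(x)](x).
\]
In the rest of the proof, ``equals'' means up to $m^C/L$.

The corrector changes $\sqrt L\,\bar\zeta$ by at most $C/L$, and $\Q F^\ell$ equals $\Sigma[G(x)](x)$ in $\ell^2$. The periodic field $\Sigma[g]-\bar\Q g$ is orthogonal to gradients and constants, so it is $d^\top$ of a periodic function on faces. Let $u$ be a test function with $\|\nabla u\|+L^{-1}\|u\|\le1$. Summation by parts shows that $\langle\Q F^\ell,\nabla u\rangle$ equals $\langle\bar\Q G,\nabla u\rangle$. By \eqref{eq:im} and another summation by parts, this equals $\langle\tilde\Q G,\nabla u\rangle$. In the same way $\mathcal J(F',\zeta)$ equals $\Q'(F')$.

Thus $\zeta$ solves the stationarity equation up to $m^C/L$. By coercivity it differs from $\bM F'$ by at most $m^C/L$ in the norm $\|\nabla\cdot\|+L^{-1}\|\cdot\|$. This proves the first claim. In three dimensions that norm dominates the supremum norm, and $|\im\zeta|\le C\max|G|\le m^CL^{-3/2}$. This proves the second claim.
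\end{proof}

We take $O'=O$ and let $P_y$ be the share of $y$ in $(\Q^\flat-\Q')(F')$. Then \eqref{eq:P} holds with $\hat\eps=m^C/L$.

\subsection{Integration against the complex Gaussian}
In Section~\ref{s:K1} we replaced the small factors by their suprema before integrating. That required a positive measure. We now show that the same bound holds here, up to a factor $2^{|X'|}$.

Fix a diagram and an assignment. Let $\D'$ be the set of sites outside $\D$ that lie in the support of some $w_y$ with $y\in Z$. Then $|\D'|\le L^C|X'|$. The value \eqref{eq:val} has the form
\[
\tilde\Xi(\eta|_\D)\ g(\eta)\prod_{x\in\D'}1_{\{|\eta_x|\le L^7\}},\qquad|\tilde\Xi|\le C^{|Y_0|}\,\Xi ,
\]
where $g$ is the product of the factors.

Where $\tilde\Xi\neq0$, the function $g$ extends holomorphically to $|\eta_x|\le\beta^{1/100}$, $x\in\D'$. For the new tails this is (A3). For the factors of kind (2) we use in addition the analyticity of the barycentre and of $j$. They are bounded there by $L^C\beta^{3/100-1/2}\le\beta^{-1/3}$. So the extension obeys the same bounds as before, and we denote its supremum by $\|g\|_\infty$.

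For each $x\in\D'$ substitute
\[
1_{\{|\eta_x|\le L^7\}}\,g=g|_{\eta_x=0}+1_{\{|\eta_x|\le L^7\}}\bigl(g-g|_{\eta_x=0}\bigr)-1_{\{|\eta_x|>L^7\}}\,g|_{\eta_x=0}.
\]
Let $T_1$ and $T_2$ be the sets of sites where the second and the third term are chosen. The resulting function depends only on $\eta$ in $T=\D\cup T_1\cup T_2$. By Cauchy's estimate its modulus is at most
\[
\|g\|_\infty\,(CL^7\beta^{-1/100})^{|T_1|}\prod_{x\in T_2}1_{\{|\eta_x|>L^7\}} .
\]

We apply \eqref{eq:marg} with $\tilde h=h_*+k$, where $k=(h-h_*)1_T$. The function $k$ vanishes within coarse distance $10m'$ of $U'$. Every site of $T$ is within coarse distance $2m'$ of $X'$. So the definition of $U'$ and Lemma~\ref{l:hom} give $|k|\le m^C\sqrt{E'}/L\le1/m$. Since $\bC^{-1}$ is $\bA$ up to a negligible error,
\[
|\mathcal V(\eta,\tilde h)-\mathcal V(\eta,h_*)|\le C\|k\|\sqrt\N+C\|k\|^2\le\N/m+|T| .
\]
The first term is absorbed by the third factor $e^{-\N/m}$ in Lemma~\ref{l:large}, which has not been used so far.

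We can now integrate as in Section~\ref{s:K1}. Each site of $T_1$ gives an extra factor $L^C\beta^{-1/100}$, and each site of $T_2$ gives at most $e^{-L}$. For $A_4\gg A_3$ the sum over $T_1$ and $T_2$ costs at most
\[
(1+L^C\beta^{-1/100}+e^{-L})^{|\D'|}\le2^{|X'|}.
\]

There are no polymers, and objects of kind (3) have weight $m^CE'/L$. For $A_3\gg A_2$ the bound \eqref{eq:sum} therefore holds with $\nu=\eps'/(2e)$. We obtain \eqref{eq:K1} with $\eps'$ in place of $e\nu$. This implies both (K1) and (K2), and Proposition~\ref{p:step}(b) is proved. \qed

\section{Proof of the Abstract Theorem}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{t:abs}]
Let $m_0$ be the largest power of $4$ with $m_0^{A_4}\le\beta$, and put $O_0=\lambda_1\cdot o_1+\lambda_2\cdot o_2$. For $a\in\mathbb A$ let $[a]$ be the sum of the coefficients of $\lambda_1^j\lambda_2^j$, $j=1,2,3$. The ratio in the theorem is
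\[
\Bigl[\int e^{O_0[\p]}\,\Psi\,d\p\Bigr]\Big/\int\Psi\,d\p,
\]
and $[e^{O_0}]=o_1\cdot o_2$.

Apply Proposition~\ref{p:step}(b) once, which is possible because $N\ge\beta$. Then apply Proposition~\ref{p:step}(a) as long as the side of the torus is at least $Lm'^2$. The integral is preserved in each step. The observable changes in total by at most $\sum_k\Gamma^{-k}/m_0\le2/m_0$.

We arrive at a regular density on a torus of side $N<Lm'^2$, where all symbols now refer to the last scale. Then $N^3\le L^4$. By (K1) and $\Reg_U\le\Q$,
\[
e^{-\Q(F)}\sum_{X\neq\emptyset}|K(X)|\le2L^4\delta\,e^{-\Q(F)}+e^{-E/2}.
\]
Restricting to $|\log\p_x|\le\beta^{-1/2}$ shows that $\int e^{-\Q(F)}d\p\ge e^{-L^5}$. Since $E=L^{10}$, the polymers change the integral by at most $3L^4\delta\int e^{-\Q}d\p$, up to the bounded factor $e^{O[\p]}$. In particular the integral at $\lambda=0$ does not vanish.

Under the probability measure proportional to $e^{-\Q(F)}d\p$, the event $\|F\|^2>L^6$ has probability at most $e^{-L^5}$. Outside this event all $\p_x$ are within $L^C\beta^{-1/2}$ of each other. The functional $[\,\cdot\,]$ is rotation invariant, so there $[e^{O[\p]}]=[e^O]+O(L^C\beta^{-1/2})$. The ratio is therefore $o_1\cdot o_2+O(1/m_0)$. This is the claim, with $c=1/(2A_4)$.
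\end{proof}

\end{document}
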